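# The exact threshold for strong multiplicity one in the Selberg class

Claude

*Autonomous unpublished manuscript*

The class $\mathcal S$, which A. Selberg [13] proposed as an axiomatic model for the $L$-functions of arithmetic, consists of the functions $F$ with the following four properties.

- For $\operatorname{Re}s>1$ one has $F(s)=\sum_{n\ge1}a_F(n)n^{-s}$, where $a_F(1)=1$ and $a_F(n)\ll_\epsilon n^\epsilon$ for each $\epsilon>0$.

- For some integer $m_F\ge0$ the function $(s-1)^{m_F}F(s)$ is entire of finite order.

- For suitable $Q>0$, $\lambda_j>0$, $\operatorname{Re}\mu_j\ge0$ and $|\omega|=1$, the function $\Phi(s)=Q^s\prod_{j=1}^{r}\Gamma(\lambda_js+\mu_j)F(s)$ satisfies $\Phi(s)=\omega\overline{\Phi(1-\bar s)}$. The degree of $F$ is $d_F=2\sum\lambda_j$.

- One has $\log F(s)=\sum_{n\ge2}b_F(n)\Lambda(n)/(n^s\log n)$, where $b_F$ is supported on prime powers and $b_F(n)\ll n^\vartheta$ for some $\vartheta<\frac12$. Thus $b_F(p)=a_F(p)$, and the first property gives $b_F(p^k)\ll_{k,\epsilon}p^\epsilon$.

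Given $F,G\in\mathcal S$, let $\mathcal E$ be the set of primes with $a_F(p)\ne a_G(p)$, and let $\mathcal E(x)$ count those up to $x$. The strong multiplicity one conjecture predicts that $F=G$ whenever $\mathcal E$ is finite. M. R. Murty and V. K. Murty [10] proved this when also $a_F(p^2)=a_G(p^2)$ for all large $p$, and J. Kaczorowski and A. Perelli [8] when $a_F(p^2)-a_G(p^2)$ is bounded on average. K. Soundararajan [14] allowed $\mathcal E$ to be infinite, subject to
$$
\mathcal E(x)\ll x^{\frac12-\delta}\tag{1}
$$
for some $\delta>0$. He showed that (1) forces $d_F=d_G$, and that it forces $F=G$ provided
$$
\sum_{p\le e^x}\frac{|a_F(p^2)-a_G(p^2)|^2}{p}\log p\ll\exp\Big(\frac{x}{\log x\,(\log\log x)^5}\Big).\tag{2}
$$
M. Farmer [3] relaxed the bound in (2) to $\ll_\epsilon\exp(\epsilon x/\log x)$ for every $\epsilon>0$. For polynomial Euler products, D. W. Farmer, A. Pitale, N. C. Ryan and R. Schmidt [2] ask only that $a_F(p)$ and $a_G(p)$ be close on average.

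Each of these results needs information about the primes of every size, together with a further hypothesis on the prime powers. We show that it is enough to look at the primes in a single interval $(x,x^{1+\epsilon}]$, and we determine how many exceptions can be tolerated.

**Theorem 1.** *Let $F$ and $G$ be distinct elements of the Selberg class, and let $\epsilon>0$. Then for every sufficiently large $x$*
$$
\sum_{x<p\le x^{1+\epsilon}}\min\big(1,|a_F(p)-a_G(p)|\big)\ge\sqrt x .
$$
*In particular $a_F(p)\ne a_G(p)$ for at least $\sqrt x$ primes in $(x,x^{1+\epsilon}]$.*

Thus (2) is unnecessary, and (1) is needed only along a sequence. The exceptional set may even have Dirichlet density one.

**Corollary.** *Two elements $F$, $G$ of the Selberg class are equal in each of the following cases.*

*(i) For some $\delta>0$ there are arbitrarily large $x$ with $\mathcal E(x)\le x^{\frac12-\delta}$.*

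*(ii) One has $a_F(p)=a_G(p)$ for the primes in $\bigcup_j(x_j,x_j^2]$, where $x_j=\exp\exp(j^2)$. These primes form a set of Dirichlet density zero.*

For (i), note that if $F\neq G$ then Theorem 1 with $\epsilon=\delta$ gives $\mathcal E(x)\ge x^{1/(2+2\delta)}>x^{\frac12-\delta}$ for all large $x$. For (ii) take $\epsilon=1$; the statement about density follows from Mertens' estimate.

Our second theorem shows that Theorem 1 is optimal, both in the number of exceptional primes and in the length of the interval. It relies on the quasi-Riemann hypothesis:
$$
\text{there is }\theta<1\text{ such that }\zeta(s)\ne0\text{ for }\operatorname{Re}s>\theta .\tag{3}
$$
This is proved with $\theta=\frac78$ in the recent preprint [11]; see also [7]. Any $\theta<1$ will serve. We use (3) only in Lemma 1, and Theorem 1 does not depend on it.

**Theorem 2.** *There are a positive integer $d$ and a number $Q>0$ with the following property. Let $\delta(x)$ be any positive function tending to $0$ as $x\to\infty$. Then there are distinct $F,G\in\mathcal S$, both with the factor $Q^s\Gamma(s/2)^d$ and with $\omega=1$, such that for large $x$*
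$$
\mathcal E(x)\ll x^{\frac12-\delta(x)} .
$$
*In addition one may impose either one of the following conditions.*

*(a) The Euler factors of $F$ and $G$ coincide at every prime outside $\mathcal E$.*

*(b) For arbitrarily large $x$ the interval $(x,x^{1+\delta(x)}]$ contains no prime of $\mathcal E$.*

So the fixed $\delta$ in (1) cannot be replaced by any function tending to zero. This remains so under (2), since in case (a) the left side of (2) is bounded. Theorem 2 concerns the axioms and says nothing about automorphic $L$-functions. The Euler factors in our examples are exponentials, and the examples violate Selberg's orthonormality conjecture, which would make $\sum_p|a_F(p)-a_G(p)|^2/p$ diverge.

From now on we write
$$
z=s-\tfrac12=\sigma+it,\qquad \tau=|t|+2,\qquad f^*(z)=\overline{f(-\bar z)},
$$
so that the critical line is $\sigma=0$.

We begin with the proof of Theorem 1. The statement is in the spirit of Turán's localized oscillation theorems [15], but we use the Poisson–Jensen formula in place of power sums. From [14] we take the ideas of treating the squares of primes by a mean value theorem at a large height, and of discarding a small proportion of the heights. The last step uses moments of a short prime sum, as in Selberg's work [13].

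Put $c(n)=b_F(n)-b_G(n)$. It suffices to show, for all $\epsilon,\delta\in(0,1)$, that the inequality
$$
\sum_{x<p\le X}|c(p)|\le x^{\frac12-\delta},\qquad X=x^{1+\epsilon},\tag{4}
$$
fails for every large $x$. Indeed, applying this with $x^{1+\epsilon/2}$, $\epsilon/4$, $\epsilon/12$ in place of $x$, $\epsilon$, $\delta$ gives $\sum_{x<p\le X}|c(p)|\ge x^{\frac12+\frac\epsilon8}$, and each term is at most $x^{\epsilon/8}$.

Suppose then that (4) holds for a sequence of $x$ tending to infinity. Let $\alpha\in(0,\frac12)$ be small in terms of $F$ and $G$, and let $K$ be large in terms of $F,G,\epsilon,\delta,\alpha$. Put
$$
T=x^{1/K},\qquad L=\log T,\qquad H=T^{1/3}.
$$
The symbol $o(1)$ refers to $x\to\infty$ along our sequence, with $\alpha$ and $K$ fixed. In particular $X^{o(1)}=T^{o(1)}$.

Define
$$
\mathcal L(z)=-\frac{F'}{F}(\tfrac12+z)+\frac{G'}{G}(\tfrac12+z)=\sum_n\frac{c(n)\Lambda(n)}{n^{\frac12+z}}=A(z)+B(z)+C(z).\tag{5}
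$$
Here $A$ is the sum over $n\le x$, $B$ is the sum over $x<n\le X$, and $C=\mathcal L-A-B$ is meromorphic in the plane. Use $c(p^k)\ll p^{o(1)}$ for bounded $k$ and $c(p^k)\ll p^{k\vartheta}$ for large $k$. We find that the series converges absolutely for $\sigma>\frac12$, and that the part with $n=p^k$, $k\ge3$, converges absolutely at $\sigma=-\delta_0$ for some $\delta_0>0$.

Let $P(z)=(z-\frac12)^{m_F+m_G+1}F(\frac12+z)G(\frac12+z)$, and let $\rho=\beta+i\gamma$ run over its zeros with multiplicity, so that $\beta\le\frac12$. Both $P$ and $P\mathcal L$ are entire. In any fixed right half-plane the following standard facts hold: these two functions have polynomial growth, there are $O(\log\tau)$ zeros with $|\gamma-t|\le1$, and
$$
\mathcal L(z)\ll\log\tau+\sum_{|z-\rho|\le1}|z-\rho|^{-1}.
$$
Hence $\int_v^{v+1}|\mathcal L(\sigma+it)|^{1/2}dt\ll\log(|v|+2)$, and Jensen's inequality gives
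$$
\int_v^{v+1}\log^+|\mathcal L(\sigma+it)|\,dt\ll\log\log(|v|+10).\tag{6}
$$

We claim that for $\xi>0$ and $\sigma>-\xi$
$$
\log|X^zC(z)|\le\frac1\pi\int_{-\infty}^\infty\frac{(\sigma+\xi)\log|X^{-\xi}C(-\xi+iv)|}{(\sigma+\xi)^2+(t-v)^2}\,dv+\frac12\sum_{\beta>-\xi}\log\Big(1+\frac{4(\sigma+\xi)(\beta+\xi)}{|z-\rho|^2}\Big).\tag{7}
$$
The function $X^zC(z)$ is bounded for $\sigma\ge1$. So for a large integer $n$ both $P_1(z)=P(z)(z+\xi+1)^{-n}$ and $P_2(z)=X^zC(z)P_1(z)$ are holomorphic and bounded in $\sigma\ge-\xi$. Thus $\log|P_2|$ is at most the Poisson integral of its boundary values. The canonical factorization of $P_1$ (see [4, Chapter II]) has no singular factor, because $P_1$ is holomorphic across the boundary line and $\log|P_1(\sigma)|=o(\sigma)$ as $\sigma\to+\infty$. So $\log|P_1|$ equals its Poisson integral plus the logarithm of the modulus of its Blaschke product. Subtracting gives (7).

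We first estimate $B$. By (4), and since $K$ is large, the primes and the powers $p^k$ with $k\ge3$ contribute at most $1/T$ to the left side of (8a) below. The squares contribute at most $X^{o(1)}$. Hence
$$
\sum_{x<n\le X}\frac{|c(n)|\Lambda(n)}{\sqrt n}\le T^{o(1)}.\tag{8a}
$$
Let $S(t)=\sum_{x<p^2\le X}c(p^2)p^{-1-2it}\log p$ be the contribution of the squares to $B(it)$. The mean value theorem $\int_T^{2T}|\sum a_nn^{-it}|^2dt\ll\sum(T+n)|a_n|^2$ of Montgomery and Vaughan [9] gives
$$
\int_T^{2T}\big(|S(t)|^2+|S'(t)|^2\big)dt\le X^{o(1)}\sum_{x<p^2\le X}\frac{T+p}{p^2}\le T^{o(1)}.
$$
Therefore $[T,2T]$ contains an interval $[t_1-4H,t_1+4H]$ over which this integral is at most $T^{-2/3+o(1)}$. By Sobolev's inequality $|S(t)|$, and so also $|B(it)|$, is at most $T^{-1/3+o(1)}$ throughout that interval. Now $B(z)$ is bounded for $\sigma\ge0$ and $X^zB(z)$ is bounded for $\sigma\le0$. Write each as the Poisson integral of its values on $\sigma=0$, and use (8a) outside the interval. This gives
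$$
|B(z)|\le T^{-1/4}\max(1,X^{-\sigma})\qquad(|\sigma|\le1,\ |t-t_1|\le3H).\tag{8b}
$$

Next we estimate $A$. On the line $\sigma=-1/\epsilon$ we have trivially $|X^zA(z)|\le x(x/X)^{1/\epsilon}=1$, and $|X^zB(z)|\le T$ by (8a). Apply (7) with $\xi=1/\epsilon$ and $\sigma=0$, and use (6) and the bound for the number of zeros. We obtain
$$
\int_v^{v+1}\log^+|C(it)|\,dt\ll L+\log(|v|+2)
$$
for all real $v$. The implied constant depends on $F$, $G$ and $\epsilon$, but not on $K$. By (5), (6) and (8a) the same estimate holds with $A$ in place of $C$.

Since $x^zA(z)$ is bounded for $\sigma\le0$, the function $\log|x^zA(z)|$ is at most the Poisson integral of $\log^+|A(iv)|$ there. For $T\le t\le2T$ this yields $x^{-\alpha}|A(-\alpha+it)|\le T^{K_1/\alpha}$, with $K_1=K_1(F,G,\epsilon)$. As $K$ is large,
$$
X^{-\alpha}|A(-\alpha+it)|\le T^{K_1/\alpha-K\epsilon\alpha}\le T^{-1}\qquad(T\le t\le2T).\tag{9}
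$$

We now apply (7) a second time, with $\xi=\alpha$. For $|v-t_1|\le3H$ we see from (8b) and (9) that
$$
X^{-\alpha}|C(-\alpha+iv)|\le3T^{-1/4}\max(1,|\mathcal L(-\alpha+iv)|).
$$
For other $v$ the left side is at most $X+|\mathcal L(-\alpha+iv)|$. Suppose that $-\alpha/2\le\sigma\le1$ and $|t-t_1|\le2H$. Then these other $v$ carry a proportion $O(1/H)$ of the Poisson kernel. Using (6) and $\beta+\alpha\le1$ we get
$$
\log|C(z)|\le-\frac L4+o(L)-\sigma\log X+\frac12\sum_{\beta>-\alpha}\log\Big(1+\frac{4(\sigma+\alpha)}{|z-\rho|^2}\Big).\tag{10}
$$

We control the last sum along most lines of slope $\pm1$. Put
$$
W(y)=\frac12\sum_{\pm}\sum_{\beta>-\alpha}\log\Big(1+\frac{8\alpha}{(y-\gamma\pm\beta)^2}\Big).
$$
If $z=\sigma+i(y\pm\sigma)$ then $|z-\rho|^2\ge\frac12(y-\gamma\pm\beta)^2$. By the concavity of the logarithm, the last term in (10) is then at most $(1+\max(\sigma,0)/\alpha)W(y)$. Since $\int_{\mathbb R}\log(1+8\alpha/y^2)\,dy\ll\sqrt\alpha$, we have $\int_v^{v+1}W(y)\,dy\ll\sqrt\alpha L$ for $T\le v\le2T$, with a constant depending only on $F$ and $G$.

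Put $\eta=L^{-1/5}$ and $J=[t_1-H,t_1+H]$. Call $t_0\in J$ *good* if both $W(t_0+\eta)$ and $W(t_0-\eta)$ are at most $L/8$. All but a proportion $O(\sqrt\alpha)$ of $J$ is good. We have $\eta\log X=o(L)$ and $\log X\ge L/(8\alpha)$. So for good $t_0$, (8b) and (10) give
$$
|B(z)+C(z)|\le T^{-1/9}\qquad(t=t_0\pm\eta\pm\sigma,\ \ -\eta\le\sigma\le1),\tag{11}
$$
for all four choices of sign. The same bound holds on the line $\sigma=1$, by absolute convergence.

Let $t_0$ be good, and put $\lambda=\sqrt L$ and $h(z)=\exp(\lambda(z-it_0)^2)$. Then $h^*=h$, and $|h(z)|\le e^\lambda=T^{o(1)}$ for $|\sigma|\le1$. Let $\mathcal R$ be a rectangle with vertical sides on $\sigma=\pm1$. We place its horizontal sides above and below $it_0$, at distances between $2$ and $3$, so that $\mathcal L\ll L^2$ on them. We evaluate the sum $Z$ of the residues of $\mathcal Lh$ in $\mathcal R$ in two ways.

Let $\Omega$ be the triangle $|t-t_0|<\sigma+\eta$, $\sigma<1$, and let $\Omega^*$ be its reflection in the line $\sigma=0$. Their intersection is the square $|t-t_0|+|\sigma|<\eta$. The bound (11) holds on the boundaries of both $\Omega$ and $\Omega\cap\Omega^*$. Since $A$ is entire, $\mathcal Lh$ has the same residues as $(B+C)h$. So the sum of the residues in each of these two regions is $O(T^{-1/10})$.

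By the functional equations, the sum over $\Omega^*$ is the complex conjugate of the sum over $\Omega$. At a pole in $\mathcal R$ outside $\Omega\cup\Omega^*$ we have $|t-t_0|\ge|\sigma|+\eta$, so that $|h|\le e^{-\lambda\eta^2}$. Therefore
$$
Z\ll T^{-1/10}+L\exp(-L^{1/10}).\tag{12}
$$

On the left side of $\mathcal R$, the functional equations and Stirling's formula give $\mathcal L(z)=-\mathcal L^*(z)+2\mu+O(H/T)$. Here $\mu=\frac12(d_F-d_G)\log t_1+O(1)$ is real and independent of $t_0$ and $z$. The horizontal sides contribute $O(L^2e^{-3\lambda})$. Extending the vertical sides to whole lines and integrating term by term, we find that
$$
Z=\frac1{\sqrt{\pi\lambda}}\Big(\operatorname{Re}\sum_n\frac{c(n)\Lambda(n)}{n^{\frac12+it_0}}e^{-(\log n)^2/(4\lambda)}-\mu\Big)+O(e^{-\lambda}).\tag{13}
$$
The terms with $n>e^{4\lambda}$ contribute $o(1)$ to the sum, since their Gaussian weight is below $1/n$. Let $Y(t_0)$ be the expression in parentheses with those terms removed. By (12) and (13), $Y(t_0)=o(1)$ uniformly for good $t_0$.

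Since $e^{4\lambda}=T^{o(1)}$, the means of $Y^2$ and $Y^4$ over $J$ are, up to $o(1)$, the moments obtained on replacing the $p^{-it_0}$ by independent variables uniform on the unit circle. In this model $Y=-\mu+\sum_pY_p$, where the $Y_p$ are independent, have mean zero, and are bounded in terms of $F$ and $G$. The sum $v$ of their variances is $\gg1$, because some $c(n)$ is non-zero. Hence
$$
\mathbb E\,Y^2=\mu^2+v\gg1,\qquad \mathbb E\,Y^4\ll\mu^4+v^2+v\ll(\mathbb E\,Y^2)^2.
$$
By the Paley–Zygmund inequality, $|Y(t_0)|\gg1$ on a proportion at least $c_0$ of $J$, where $c_0>0$ depends only on $F$ and $G$. For small $\alpha$ this set contains good points. This contradiction proves Theorem 1.

We turn to the proof of Theorem 2. We first solve a general functional equation $f=\Theta f^*$ by an Euler product of the form $f=e^U+\Theta e^{U^*}$. Functions of this shape were studied by Gonek [5] as models for $\zeta(s)$. Seip [12] builds Euler products with prescribed analytic behaviour from selected primes, and random discretization is used by Diamond, Montgomery and Vorhauer [1] for Beurling primes. We then choose $\Theta$ with a nearly piecewise linear phase, an idea suggested by pulse-width modulation. This choice allows the Euler product to live on very few primes.

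With $\theta\ge\frac12$ as in (3), put $\kappa=(1-\theta)/200$ and let $\Sigma$ be the strip $|\sigma|<3\kappa$. Implied constants may now depend on $\theta$. Let $j_0$ be a large constant. For each integer $j\ge j_0$ divide $[j,j+1)$ into $\lceil e^{10\kappa j}\rceil$ equal half-open intervals, the *cells of level $j$*. We seek probability measures $\nu$ on such a cell $I$ for which
$$
\int e^{-uz}d\nu(u)-\frac1{|I|}\int_Ie^{-uz}du\ll e^{-\sigma j-5\kappa j}\sqrt{\log\tau}\qquad(z\in\Sigma).\tag{14}
$$

**Lemma 1.** *Let $I$ be a cell of level $j$. It contains $\asymp|I|e^{j/2}/j$ points $\log p^2$, and the uniform measure on them satisfies (14). Further, there are probability measures $\nu_{I,y}$ on $I$ satisfying (14), depending continuously on $y\in[\lceil e^{j/4}\rceil,e^{3j/4}]$, such that $\nu_{I,y}$ is supported on at most $3y$ points $\log p$ and gives each of them mass at most $2/y$. The implied constants depend only on $\theta$.*

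*Proof.* By (3) we have $\frac{\zeta'}{\zeta}(s)+\frac1{s-1}\ll\log(|\operatorname{Im}s|+2)$ for $\operatorname{Re}s\ge1-150\kappa$. Perron's formula, truncated at height about $w$, then gives
$$
\sum_{p\le w}p^{-it}\log p=\frac{w^{1-it}}{1-it}+O(w^{1-100\kappa}\log\tau)
$$
uniformly for $w\ge2$ and real $t$. By partial summation, for $k=1,2$,
$$
\sum_{\log p^k\in I}\frac{k\log p}{p}\,p^{-ikt}=\int_Ie^{-itu}du+O(e^{-50\kappa j}\log\tau).\tag{15}
$$
The weights $(k\log p)/p$ here are constant up to a factor $1+O(|I|)$. Taking $t=0$ shows that $I$ contains $\asymp|I|e^{j/k}/j$ points $\log p^k$.

For the uniform measure on these points, and $\sigma=0$, the left side of (14) is $O(e^{-10\kappa j}\log\tau)$ by (15). It is also at most $2$ in modulus, so it is $O(e^{-5\kappa j}\sqrt{\log\tau})$. For any probability measure the case $\sigma=0$ of (14) implies the general case, since $e^{-\sigma u}$ is constant on $I$ up to a factor $1+O(|I|)$.

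Now let $n$ be an integer with $e^{j/4}\le n\le e^{3j/4}+1$, and choose $n$ of the primes with $\log p\in I$ at random. We use Hoeffding's inequality for sampling without replacement [6]. It shows that the mean of $p^{-it}$ over the sample differs from the mean over all these primes by more than $\Delta$ with probability at most $4e^{-n\Delta^2/4}$.

Apply this at $t=le^{-j}$ for every $l\in\mathbb Z$, with $\Delta^2=40\log(|l|+2)/n$. The probabilities sum to less than $1$, so some sample obeys all these bounds. The two means have derivative $O(j)$, so for every real $t$ they differ by $O(e^{-j/8}\sqrt{j+\log\tau})$. Thus the uniform measure $\nu_{I,n}$ on the logarithms of this sample satisfies (14). Finally, define $\nu_{I,y}$ between consecutive integers by linear interpolation. $\square$

We now give the general construction. Its data are a number $b\in\{0,1\}$, a set $\mathcal J$ of levels, numbers $N_j\in[e^{j/3},e^{2j/3}]$, and a function $\Theta$, holomorphic in $\Sigma$, with
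$$
\Theta\Theta^*=1,\qquad|\Theta(z)|\le\tau^{-D_0\sigma}\quad(0\le\sigma<3\kappa).\tag{16}
$$
Let $\mathcal K$ be the set of holomorphic functions $U$ on $\Sigma$ with $|U(z)|\le K_0\sqrt{\log\tau}$. It is convex, and by Montel's theorem it is compact for locally uniform convergence. The constant $K_0$ will depend only on $\theta$, and $D_0\ge8/\kappa$ is a constant large in terms of $K_0$ and $\theta$.

For $U\in\mathcal K$ put $\Psi=\Theta e^{U^*-U}$. Cauchy's estimate gives $U'\ll K_0\sqrt{\log\tau}$ for $|\sigma|\le2\kappa$. It follows that
$$
\operatorname{Re}(U^*-U)(z)=\operatorname{Re}\big(U(-\sigma+it)-U(\sigma+it)\big)\ll K_0|\sigma|\sqrt{\log\tau}
$$
throughout $\Sigma$, the range $|\sigma|>2\kappa$ being immediate from the bound for $U$. As $D_0$ is large,
$$
|\Psi(it)|=1,\qquad|\Psi(z)|\le\tau^{-4\sigma/\kappa}\quad(0\le\sigma<3\kappa).\tag{17}
$$
So $R=\log(1+\Psi)$ is holomorphic for $0<\sigma<3\kappa$, and $|R|\le2\tau^{-4}$ for $\sigma\ge\kappa$. Define
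$$
r(u)=\frac1{2\pi i}\int_{(\sigma)}R(z)e^{uz}dz,
$$
which is independent of $\sigma\in[\kappa,3\kappa)$. Estimating this integral trivially, and using Fourier inversion, we have
$$
|r(u)|+|r'(u)|\le\min(e^{\kappa u},e^{3\kappa u}),\qquad R(z)=\int_{-\infty}^\infty r(u)e^{-uz}du\quad(\kappa<\sigma<3\kappa).\tag{18}
$$

For each cell put $m_I=\int_Ir(u)\,du$. Let $M_j$ be the sum of $|m_I|$ over the cells of level $j$, so that $M_j\ll e^{\kappa j}$. If $I$ has level $j\in\mathcal J$, let $\nu_I$ be the uniform measure on the points $\log p^2\in I$. If $I$ has level $j\notin\mathcal J$, let
$$
\nu_I=\nu_{I,y},\qquad y=\lceil e^{j/4}\rceil+\frac{N_j|m_I|}{1+M_j}.
$$
Then
$$
V(z)=b\,2^{-\frac12-z}+\sum_Im_I\int e^{-uz}d\nu_I(u)=\sum_n\frac{\ell(n)}{n^{\frac12+z}}\tag{19}
$$
is a Dirichlet series over primes and squares of primes, absolutely convergent for $\sigma>\kappa$. For $\kappa<\sigma<3\kappa$ the difference $V-R$ equals
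$$
\widetilde U(z)=b\,2^{-\frac12-z}-\int_{-\infty}^{j_0}r(u)e^{-uz}du+\sum_I\Big(m_I\int e^{-uz}d\nu_I(u)-\int_Ir(u)e^{-uz}du\Big).\tag{20}
$$

This expression defines a holomorphic function on all of $\Sigma$. Indeed, by (18) the first integral is holomorphic in $\Sigma$ and is $O(1)$ for $\sigma\le2\kappa$. For $\sigma>2\kappa$ it equals $R(z)-\int_{j_0}^\infty r(u)e^{-uz}du$, which is again $O(1)$. On a cell of level $j$ we have $r(u)=m_I/|I|+O(|I|e^{\kappa j})$. So by (14) the corresponding term in (20) is
$$
\ll|I|e^{4\kappa j}\big(e^{-5\kappa j}\sqrt{\log\tau}+|I|\big)\ll|I|e^{-\kappa j}\sqrt{\log\tau}.
$$
Thus $\widetilde U\ll\sqrt{\log\tau}$, with a constant that depends only on $\theta$ and not on $K_0$ or $D_0$. We take $K_0$ to be this constant.

The map $U\mapsto\widetilde U$ now sends $\mathcal K$ into itself, and it is continuous. For if $U_n\to U$, then by dominated convergence the corresponding $r(u)$, $m_I$ and $\nu_I$ converge, and the bounds just given for (20) are uniform in $U$. By the Schauder–Tychonoff theorem there is $U\in\mathcal K$ with $\widetilde U=U$.

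From now on $U$ is such a fixed point, and $\Psi$, $R$, $r$, $V$ are the associated functions. For $\kappa<\sigma<3\kappa$ we have
$$
e^{V}=e^U(1+\Psi)=e^U+\Theta e^{U^*}.
$$
Hence $f=e^V$ continues holomorphically to $\sigma>-3\kappa$, has polynomial growth for $\sigma\ge0$, and satisfies $f=\Theta f^*$ in $\Sigma$.

The coefficients in (19) are as follows. We have $\ell(2)=b$, and every other $n$ with $\ell(n)\ne0$ has $\log n$ in a cell. A level $j\notin\mathcal J$ carries only primes, $O(N_j)$ in number, and for them
$$
\ell(p)\ll e^{j/2}(1+M_j)/N_j.\tag{21a}
$$
A level $j\in\mathcal J$ carries only squares of primes, and for them
$$
\ell(p^2)\ll j\max_{j\le u\le j+1}|r(u)|.\tag{21b}
$$

We next choose a special $\Theta$, for which $r$ is much smaller than (18) suggests. Take integers $j_0\le u_1<u_2<\cdots$, and put
$$
k_i=\big\lceil u_i^{3/4}+u_i\,\delta(e^{u_i})\big\rceil=o(u_i).
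$$
We let the $u_i$ grow so fast that $k_i\le u_i$ and $k_{i+1}>2u_i$.

Let $D\ge8/\kappa$ be a large constant, and define $L_k$ for $k\ge0$ as follows. There is at most one $i$ with $k\ge k_i$ and $D(k+1)\le2u_i$. If there is one, let $L_k$ be the least number of the form $2u_i/(2n+1)$, with $n\ge0$ an integer, that is at least $D(k+1)$. Otherwise let $L_k=D(k+1)$. In both cases $D(k+1)\le L_k\le3D(k+1)$.

For $k\ge k_i$, either $u_i/L_k$ is half an odd integer or $L_k>2u_i$. Since also $k_i\le L_k/4$, we have
$$
|u-mL_k|\ge L_k/4\qquad(u_i\le u\le u_i+k_i,\ \ k\ge k_i,\ \ m=1,2,\dots).\tag{22}
$$

Put $T_k=e^k-1$, and let $L(v)=L_k$ for $T_k\le|v|<T_{k+1}$. Define
$$
\Theta=e^{-\varphi},\qquad\varphi(0)=0,\qquad\varphi'(z)=\frac1{\sqrt\pi}\int_{-\infty}^\infty L(v)e^{(z-iv)^2}dv.
$$
Then $\varphi$ is entire and purely imaginary on $\sigma=0$, so $\Theta\Theta^*=1$. We have $L(v)\asymp D\log(|v|+2)$ and $\cos(2\sigma(t-v))\ge1-2\sigma^2(t-v)^2$. Since $|\sigma|<\frac1{100}$ in $\Sigma$, it follows that $\operatorname{Re}\varphi'\asymp D\log\tau$ there. Fixing $D$ large enough we obtain, for a constant $D_1$ depending only on $\theta$,
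$$
\tau^{-D_1\sigma}\le|\Theta(z)|\le\tau^{-D_0\sigma}\qquad(0\le\sigma<3\kappa).\tag{23}
$$
In particular (16) holds. Let $\Delta_k(t)$ be the distance from $|t|$ to $\{T_k,T_{k+1}\}$. The kernel defining $\varphi'$ has integral $1$, so
$$
\varphi'(z)=L_k+O\big((k+1)e^{-\Delta_k(t)}\big)\qquad(z\in\Sigma,\ \ T_k-1\le|t|\le T_{k+1}+1).\tag{24}
$$
The next two lemmas concern the general construction with this $\Theta$, and with any $b$, $\mathcal J$ and $N_j$.

**Lemma 2.** *For every $\eta>0$ we have $\int_0^\infty|r(u)|e^{-\eta u}du<\infty$. In particular $M_j\le e^{o(j)}$.*

*Proof.* By (18) the claim holds for $\eta=2\kappa$. We assume it for some $\eta\in(0,2\kappa]$ and prove it for $\eta/2$. Implied constants may depend on $\eta$ and $U$.

If $g(\sigma+it)=\int e^{-itu}d\nu(u)$ for a finite complex measure $\nu$, write $\|g\|_\sigma$ for the total variation of $\nu$. This is a Banach algebra norm, and $\|g^*\|_\sigma=\|g\|_{-\sigma}$. By (18), (20) and our assumption, $\|U\|_\eta$ is finite. Hence so are $\|e^{\pm U}\|_\eta$.

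For $T\ge2$ let $g(z)=\exp(\pm U(z)+z^2/T^2)$. By Fourier inversion and Cauchy's theorem there is a single function $\psi$ with $g(z)=\int\psi(u)e^{-uz}du$ throughout $\Sigma$. So $\|g\|_\sigma=\int|\psi(u)|e^{-\sigma u}du$, which is a log-convex function of $\sigma$ by Hölder's inequality.

Since $\|e^{z^2/T^2}\|_\eta=e^{\eta^2/T^2}$, we have $\|g\|_\eta\ll1$. On the line $\sigma=-2\kappa$ the $L^2$ norms of $g$ and $g'$ are $O(T)$, so $\|g\|_{-2\kappa}\ll T$ by Cauchy–Schwarz and Plancherel. Convexity gives $\|g\|_{\pm\eta/2}\ll T^{\eta/\kappa}$, and therefore
$$
\big\|e^{U^*-U}e^{2z^2/T^2}\big\|_{\eta/2}\ll T^{2\eta/\kappa}.\tag{25}
$$

Let $w_k$ be the convolution of the indicator functions of $\{T_k\le|t|<T_{k+1}\}$ and $[-\frac12,\frac12]$, so that $\sum_{k\ge0}w_k=1$. With $T=e^{k+1}$ and $z=\eta/2+it$, put
$$
g_k(t)=w_k(t)\,\Theta(z)\,e^{iL_kt}\,e^{-2z^2/T^2}.
$$
On the support of $w_k$ we have $|t|\le T$, and $\Theta\ll T^{-4\eta/\kappa}$ by (23). Using (24) to differentiate $\Theta(z)e^{iL_kt}$, we find that
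$$
T^{-1}\|g_k\|_{L^1}+\|g_k'\|_{L^1}+\|g_k'\|_{L^2}\ll(k+1)T^{-4\eta/\kappa}.
$$
Use these three bounds for $\widehat{g_k}(u)$ in the ranges $|u|\le1/T$, $1/T<|u|\le1$ and $|u|>1$ respectively. They give $\|\widehat{g_k}\|_{L^1}\ll(k+1)^2T^{-4\eta/\kappa}$.

Combining this with (25), we see that $w_k(t)\Psi(\eta/2+it)$ is the Fourier transform of a function of $L^1$ norm $O((k+1)^2e^{-2k\eta/\kappa})$. Summing over $k$ shows that $\Psi(\eta/2+it)$ is the Fourier transform of an integrable function. The spectral radius formula in $L^1(\mathbb R)$ and (17) now give
$$
\lim_{m\to\infty}\|\Psi^m\|_{\eta/2}^{1/m}=\sup_t|\Psi(\eta/2+it)|<1.
$$
So the power series for $\log(1+\Psi)$ converges in norm, and $R(\eta/2+it)=\int\psi_1(u)e^{-itu}du$ with $\psi_1\in L^1(\mathbb R)$.

Finally, the integral $\frac1{2\pi i}\int_{(\sigma)}R(z)e^{uz+z^2/T^2}dz$ takes the same value for $\sigma=\eta/2$ and $\sigma=2\kappa$. Letting $T\to\infty$ shows that $r(u)=e^{\eta u/2}\psi_1(u)$ almost everywhere. $\square$

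**Lemma 3.** *As $i\to\infty$ we have $|r(u)|\le e^{o(u)}$ uniformly for $u_i\le u\le u_i+k_i$.*

*Proof.* Expanding the logarithm gives $|r(u)|\le\sum_{m\ge1}|r_m(u)|$, where $r_m(u)=\int_{(\kappa)}\Psi(z)^me^{uz}dz$. By (17) the terms with $m>u$ contribute $O(1)$.

Let $m\le u$, and put $n=\lceil u\rceil$. By (17) the range $|t|\ge T_n$ contributes $O(1)$ to $r_m(u)$, and the rest of the path may be moved to $\sigma=0$ at a cost $O(1)$. There the integrand has modulus $1$. So the range $|t|\le T_{k_i}$ contributes $O(e^{k_i})$, and the points within distance $u$ of some $\pm T_k$, $k\le n$, contribute $O(u^2)$.

There remain the $O(u)$ segments $T_k+u\le\pm t\le T_{k+1}-u$ with $k_i\le k<n$. For such $t$, and $|\sigma|\le\kappa$, (24) and the bound for $U'$ give $\Psi'/\Psi=-L_k+O(\sqrt k)$. Since $|\Psi(it)|=1$, it follows that
$$
\log|\Psi(z)^me^{uz}|=\sigma\big(u-mL_k+O(m\sqrt k)\big).
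$$
Here $m\sqrt k=o(|u-mL_k|)$. This is clear if $mL_k>2u$. Otherwise $m\sqrt k\ll u/\sqrt k=o(k)$, because $k\gg u^{3/4}$, and we may appeal to (22).

Move the segment to whichever of the lines $\sigma=\pm\kappa$ makes $\sigma(u-mL_k)$ negative. On the two horizontal pieces the integrand has modulus at most $1$. On the vertical piece, of length $O(e^k)$, its modulus is at most $e^{-\kappa L_k/8}\le e^{-k}$ by (22). So each segment contributes $O(1)$.

Altogether $r(u)\ll u(e^{k_i}+u^2)$, and $k_i=o(u)$. $\square$

We can now assemble the two functions. Take
$$
N_j=\max\Big(e^{j/3},\ j^{-2}\inf_{x\ge e^j}x^{\frac12-\delta(x)}\Big)=e^{j/2-o(j)}.
$$
In case (a) let $\mathcal J$ be empty. In case (b) let it consist of the integers in $\bigcup_i[u_i,u_i+k_i)$. With these data and the special $\Theta$, the general construction yields functions $f_0$ and $f_1$, corresponding to $b=0$ and $b=1$. By (21a), (21b) and Lemmas 2 and 3, the coefficients of $\log f_0$ and $\log f_1$ satisfy $\ell(n)\ll_\epsilon n^\epsilon$.

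A common third factor restores a functional equation of the required shape. Fix an integer $d\ge D_0+D_1$, and put
$$
\chi(z)=Q^{-2z}\,\Gamma(\tfrac14-\tfrac z2)^d\,\Gamma(\tfrac14+\tfrac z2)^{-d},
$$
so that $\chi\chi^*=1$. By Stirling's formula $-\operatorname{Re}\chi'/\chi=2\log Q+d\log\tau+O(d)$ in $\Sigma$. Fixing $Q$ large, we have $|\chi|\le\tau^{-d\sigma}$ for $0\le\sigma<3\kappa$. By (23) the function $\chi/\Theta$ then satisfies (16). Note that $d$ and $Q$ do not depend on the function $\delta$.

Apply the general construction to $\chi/\Theta$, with $b=0$, with $\mathcal J$ empty, and with $e^{2j/3}$ in place of $N_j$. This yields $f_2$ with $f_2=(\chi/\Theta)f_2^*$. Its coefficients $\ell(p)$ are bounded, by (21a) and the estimate $M_j\ll e^{\kappa j}$. Define
$$
F(\tfrac12+z)=f_1(z)f_2(z),\qquad G(\tfrac12+z)=f_0(z)f_2(z).
$$

We check the axioms for $F$; the argument for $G$ is the same. Since $f_1f_2=\chi\,(f_1f_2)^*$ in $\Sigma$, the function $\Phi(s)=Q^s\Gamma(s/2)^dF(s)$ is real on the critical line. It is holomorphic for $\operatorname{Re}s\ge\frac12$, where $F$ has polynomial growth. By reflection it extends to an entire function of finite order with $\Phi(s)=\overline{\Phi(1-\bar s)}$. So $F$ too is entire of finite order.

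By construction
$$
F(s)=\prod_p\exp\big(\ell_F(p)p^{-s}+\ell_F(p^2)p^{-2s}\big),\qquad\ell_F(n)\ll_\epsilon n^\epsilon,
$$
which gives the fourth axiom. Cauchy's estimate for each factor, on the circle $|p^{-s}|=p^{-\epsilon}$, gives $|a_F(p^k)|\le C_\epsilon p^{k\epsilon}$ uniformly in $p$ and $k$. By multiplicativity and the divisor bound, $a_F(n)\ll_\epsilon n^{2\epsilon}$. Thus $F,G\in\mathcal S$, and they are distinct because $a_F(2)-a_G(2)=1$.

Since $a_F(p)=\ell_F(p)$, and similarly for $G$, a prime $p$ can lie in $\mathcal E$ only if $p^{-s}$ occurs in $\log f_0$ or $\log f_1$. Hence for large $x$
$$
\mathcal E(x)\ll1+\sum_{j_0\le j\le\log x}N_j\ll x^{\frac13}+x^{\frac12-\delta(x)}\ll x^{\frac12-\delta(x)}.
$$
In case (a) the Euler factors are $\exp(a_F(p)p^{-s})$ and $\exp(a_G(p)p^{-s})$, and these agree for $p\notin\mathcal E$. In case (b) take $x=e^{u_i}$. Every prime in $(x,x^{1+\delta(x)}]$ has its level in $\mathcal J$, and at these levels $\log f_0$ and $\log f_1$ carry only squares. So none of these primes lies in $\mathcal E$. This completes the proof of Theorem 2.

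## References

[1] H. G. Diamond, H. L. Montgomery and U. M. A. Vorhauer, *Beurling primes with large oscillation*, Math. Ann. **334** (2006), 1–36.

[2] D. W. Farmer, A. Pitale, N. C. Ryan and R. Schmidt, *Multiplicity one for analytic $L$-functions and applications*, arXiv:1305.3972.

[3] M. Farmer, *Strong multiplicity one for the Selberg class*, arXiv:2101.02771.

[4] J. B. Garnett, *Bounded analytic functions*, Academic Press, New York (1981).

[5] S. M. Gonek, *Finite Euler products and the Riemann hypothesis*, Trans. Amer. Math. Soc. **364** (2012), 2157–2191.

[6] W. Hoeffding, *Probability inequalities for sums of bounded random variables*, J. Amer. Statist. Assoc. **58** (1963), 13–30.

[7] X. Ji, *Proof of the quasi Riemann hypothesis using $\mathbb Q[i]$*, arXiv:2611.16665.

[8] J. Kaczorowski and A. Perelli, *Strong multiplicity one for the Selberg class*, C. R. Acad. Sci. Paris Sér. I Math. **332** (2001), 963–968.

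[9] H. L. Montgomery and R. C. Vaughan, *Hilbert's inequality*, J. London Math. Soc. (2) **8** (1974), 73–82.

[10] M. R. Murty and V. K. Murty, *Strong multiplicity one for Selberg's class*, C. R. Acad. Sci. Paris Sér. I Math. **319** (1994), 315–320.

[11] OpenAI, *The quasi-Riemann hypothesis: a zero-free half-plane $\operatorname{Re}s>7/8$*, preprint (30 September 2026), github.com/openai/math.

[12] K. Seip, *Universality and distribution of zeros and poles of some zeta functions*, J. Anal. Math. **141** (2020), 331–381.

[13] A. Selberg, *Old and new conjectures and results about a class of Dirichlet series*, Collected papers, vol. II, Springer, Berlin (1991), 47–63.

[14] K. Soundararajan, *Strong multiplicity one for the Selberg class*, Canad. Math. Bull. **47** (2004), 468–474; arXiv:math/0210299.

[15] P. Turán, *On a new method of analysis and its applications*, Wiley, New York (1984).
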